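\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathcal{P}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Superlinear bounds in Maxwell's problem\\ for equal charges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the field of $N$ equal point charges in $\R^3$ can have
$cN^{3/2}$ nondegenerate equilibria. The charges lie on a sphere, and
the equilibria fill any prescribed smaller concentric ball with a mesh
of order $N^{-1/2}$. This order of the mesh is optimal.
\end{abstract}

\section{Introduction}

Unit charges placed at points $a_1,\ldots,a_N\in\R^3$ generate the
potential
$$
V(x)=\sum_{i=1}^N\frac1{|x-a_i|}.
$$
A critical point of $V$ is called an {\it equilibrium}. It is {\it
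nondegenerate} if the Hessian of $V$ is invertible there. Let $E(N)$
be the largest number of nondegenerate equilibria that $N$ unit
charges at distinct points can have. Morse and Cairns~\cite{MC} showed
that for almost every configuration all equilibria are nondegenerate.
In this case each of them has index $1$ or $2$, and the numbers
$m_1,m_2$ of equilibria of these two kinds satisfy
\begin{equation}\label{morse}
m_2-m_1=N-1;
\end{equation}
see also~\cite{EFO}. In particular, $E(N)\ge N-1$.

The problem of counting equilibria goes back to
Maxwell~\cite[\S113]{Max}. Gabrielov, Novikov, and Shapiro~\cite{GNS}
stated as Maxwell's conjecture that $N$ charges of arbitrary sizes
have at most $(N-1)^2$ nondegenerate equilibria. Tsai~\cite{T}
confirmed it for three equal charges. Recently Arathoon, Ball, and
Kvalheim~\cite{ABK} refuted it with five positive charges, two of
which are much smaller than the others. The general upper bounds
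of~\cite{GNS}, Zolotov~\cite{Z}, and Edelsbrunner, Fillmore, and
Oliveira~\cite{EFO} grow at least exponentially with $N$. So does the
bound of Enciso and Peralta-Salas~\cite{EP}, who proved that charges
of one sign always have finitely many equilibria.

Our subject is the growth of $E(N)$ as $N\to\infty$. The best lower
bound so far is due to Edelsbrunner, Fillmore, and
Oliveira~\cite{EFO}. By iterating a square antiprism they obtained
$$
E(N)\ge\frac{25}7(N-1),\qquad N=8,8^2,8^3,\ldots.
$$
With positive charges of rapidly decreasing sizes, the ratio $25/7$
was raised to $10$ in~\cite{ABK}. These constructions leave open
whether $E(N)/N$ is bounded.

There is also a geometric conjecture which concerns equal charges
specifically. Gabrielov, Novikov, and
Shapiro~\cite[Conjecture~1.8(a)]{GNS} suggested that for unit charges
in generic position the number $m_j$ is at most the number of certain
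cells, called effective, of dimension $j$ in the Voronoi diagram of
the charges. A counterexample with $24$ charges is given
in~\cite{EFO}. It does not decide whether the conjecture holds up to a
constant factor.

We answer both questions in the negative. Our tool is the method by
which Bondarenko, Radchenko, and Viazovska~\cite{BRV} obtained
spherical designs of optimal size. It combines a gradient flow with
the following fact from degree theory; see~\cite[Th.~1.2.6,
Th.~1.2.9]{OCC}.

\medskip\noindent
{\sc Theorem A. }{\it Let $\Omega$ be a bounded open neighborhood of
the origin in a finite-dimensional Euclidean space, and let $f$ be a
continuous map from $\overline\Omega$ to this space. If $(x,f(x))>0$
on $\partial\Omega$, then $f$ has a zero in $\Omega$.}

\medskip
Here is our main result. Throughout, $c$ and $C$ stand for positive
absolute constants.

\begin{theorem}\label{main}
For every $\rho\in(0,1)$ there are constants $C_\rho$ and $N_\rho$
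with the following property. For each $N\ge N_\rho$ one can place unit
charges at $N$ distinct points of the unit sphere so that every point
of the ball $|x|\le\rho$ lies within $C_\rho N^{-1/2}$ of a
nondegenerate equilibrium. In particular, for all large $N$,
$$
E(N)\ge cN^{3/2}.
$$
\end{theorem}

It follows that the Voronoi bound of~\cite{GNS} can fail by a factor
of order $\sqrt N$.

\begin{corollary}\label{vor}
For each large $N$ there is a nonempty open set of configurations of
$N$ unit charges, almost all of which satisfy $m_1,m_2\ge cN^{3/2}$
and have a Voronoi diagram with at most $30N$ cells of all dimensions.
\end{corollary}

The mesh in Theorem~\ref{main} cannot be made finer, wherever the
charges are placed.

\begin{theorem}\label{sharp}
For any $N$ unit charges in $\R^3$, every open ball of radius $r$
without charges contains a ball of radius $crN^{-1/2}$ without
equilibria.
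\end{theorem}

Theorem~\ref{sharp} bounds the mesh of the equilibria and not their
number. We do not determine the exact order of $E(N)$.

Section 2 describes the plan of the proof. Section 3 collects the
estimates we need. Theorem~\ref{main} and Corollary~\ref{vor} are
proved in Section 4, and Theorem~\ref{sharp} in Section 5.

\section{Preliminaries and the main idea}

Let $\mu$ be the rotation invariant probability measure on the unit
sphere $S^2$, and let $(P,Q)=\int PQ\,d\mu$. Denote by $L_l$ the
Legendre polynomial of degree $l$, so that $|L_l|\le L_l(1)=1$ on
$[-1,1]$. If $Y$ is a homogeneous harmonic polynomial of degree $j$
and $x\in S^2$, then
\begin{equation}\label{repr}
(2l+1)\int_{S^2}L_l(x\cdot y)Y(y)\,d\mu(y)=
\begin{cases}Y(x)&\text{if $j=l$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
If all $|a_i|\ge1$, then for $|x|<1$ the potential expands into
homogeneous harmonic polynomials:
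\begin{equation}\label{exp}
V=\sum_{l\ge0}V_l,\qquad
V_l(x)=\sum_{i=1}^N\frac{|x|^l}{|a_i|^{l+1}}
L_l\Big(\frac{x\cdot a_i}{|x||a_i|}\Big),\qquad
|V_l(x)|\le N|x|^l.
\end{equation}
We also recall that a function $w$ harmonic in the ball $B(x,s)$
satisfies
\begin{equation}\label{cauchy}
|\nabla w(x)|\le\frac3s\sup_{B(x,s)}|w|.
\end{equation}

Let $\p_t$ be the space of polynomials on $S^2$ that have degree at
most $t$ and mean value zero. For $a\in S^2$ put
$$
G_a(y)=\sum_{l=1}^t(2l+1)L_l(a\cdot y).
$$
By~\eqref{repr} we have $(G_a,P)=P(a)$ for $P\in\p_t$. When the
charges lie on $S^2$, formula~\eqref{exp} gives
\begin{equation}\label{link}
G_{a_1}+\cdots+G_{a_N}=\sum_{l=1}^t(2l+1)V_l\qquad\text{on }S^2.
\end{equation}
The left side vanishes exactly when the charges form a spherical
$t$-design. The field inside the sphere is then very weak. This is the
Faraday cage of Korevaar and Meyers~\cite{KM}.

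In~\cite{BRV} a zero of the sum~\eqref{link} is found, for
$N\ge Ct^2$, by moving well distributed points along the gradient of a
polynomial $P$ and applying Theorem A in the variable $P$. The
hypothesis of Theorem A is stable under perturbations, so the same
argument makes this sum equal to {\it any} small element of $\p_t$.
Thus about $t^2$ equal charges can reproduce, up to order $t$, a small
multiple of any harmonic function. The small factor has no effect on
critical points.

It remains to choose the harmonic function. The function
$e^{\sqrt2X_3}\sin X_1\sin X_2$ is critical along a square array of
vertical lines. A small multiple of $e^{X_1}\cos X_3$ breaks each of
these lines into a row of isolated critical points. After rescaling,
we get about $t^3$ critical points in the unit ball from a function
that is well approximated by its Taylor polynomial of degree $t$. The
idea of cancelling the first terms of~\eqref{exp} and reading the
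equilibria off a harmonic model was used in~\cite{ABK}. There the
model has degree four, and the cancellation comes from adjusting the
sizes of the charges.

\section{Auxiliary results}

Closed sets $R_1,\ldots,R_N$ form an {\it area-regular partition} of
$S^2$ if they cover $S^2$ and each has measure $1/N$. We use two known
results on such partitions. The first can be found in Bourgain,
Lindenstrauss~\cite{BL} and Kuijlaars, Saff~\cite{KS}.

\medskip\noindent
{\sc Theorem B. }{\it There is a constant $B_0$ such that, for every
$N$, the sphere $S^2$ has an area-regular partition into $N$ sets of
geodesic diameter at most $B_0N^{-1/2}$.}

\medskip
The second is the case $d=2$ of~\cite[Corollary~1]{BRV}, with
$3\sqrt2$ rounded up to $5$. It rests on the Marcinkiewicz--Zygmund
inequality of Mhaskar, Narcowich, and Ward~\cite{MNW}. We write
$\nabla_S$ for the gradient along the sphere.

\medskip\noindent
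{\sc Theorem C. }{\it There is a constant $r_0>0$ with the following
property. Suppose that all sets of an area-regular partition
$R_1,\ldots,R_N$ have geodesic diameter less than $r_0/(t+1)$, and
let $y_i\in R_i$. Then for all $P\in\p_t$,
\begin{equation}\label{mz}
\frac15\int_{S^2}|\nabla_SP|\,d\mu\le
\frac1N\sum_{i=1}^N|\nabla_SP(y_i)|\le5\int_{S^2}|\nabla_SP|\,d\mu.
\end{equation}}

We will also need the Poincar\'e inequality
\begin{equation}\label{poinc}
\int_{S^2}|P|\,d\mu\le\pi\int_{S^2}|\nabla_SP|\,d\mu,\qquad P\in\p_t.
\end{equation}
Indeed, the left side is at most $\iint|P(x)-P(y)|\,d\mu(x)d\mu(y)$.
If $\gamma_{xy}:[0,1]\to S^2$ is the shortest geodesic from $x$ to
$y$, then the integrand is at most
$\pi\int_0^1|\nabla_SP(\gamma_{xy}(s))|\,ds$. By rotation invariance,
$\gamma_{xy}(s)$ has distribution $\mu$ for each $s$.

Now we introduce the model. For an integer $k\ge20$ define the
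harmonic function
\begin{equation}\label{model}
u(X)=e^{\sqrt2X_3}\sin X_1\sin X_2+e^{X_1-3k}\cos X_3,\qquad X\in\R^3.
\end{equation}
It is a linear combination of exponentials $e^{\zeta\cdot X}$, where
$\zeta\in\mathbb{C}^3$ has Hermitian norm at most $2$. The moduli of
the coefficients add up to at most $2$. Hence the derivatives of $u$
and the homogeneous terms $u_l$ of its Taylor series at the origin
satisfy
\begin{equation}\label{ubounds}
\|D^ju(X)\|\le2^{j+1}e^{2|X|},\qquad
|u_l(X)|\le\frac{2\,(2|X|)^l}{l!},
\end{equation}
where $\|\cdot\|$ is the norm of a multilinear form. Each $u_l$ is
harmonic.

\begin{lemma}\label{crystal}
Let $|X^0|\le k-10$. If $w$ is harmonic in $B(X^0,10)$ and
$|w|\le e^{-31k}$ there, then $u+w$ has a nondegenerate critical point
in $B(X^0,4)$.
\end{lemma}

\begin{proof}
We first find a critical point of $u$. Write
$\alpha=e^{\sqrt2X_3}$ and $\beta=e^{X_1-3k}$. If $X_1,X_3\in\pi\Z$,
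then
$$
\partial_1u=\alpha\cos X_1\sin X_2+\beta\cos X_3,\qquad
\partial_2u=\partial_3u=0,
$$
and both cosines equal $\pm1$. Let $q$ be a point of $\pi\Z^3$ nearest
to $X^0$. Then $|q-X^0|\le\sqrt3\pi/2<2.8$. Since $|q|\le k$, on the
line $X_1=q_1$, $X_3=q_3$ we have
$$
\beta/\alpha=e^{q_1-\sqrt2q_3-3k}\le e^{(\sqrt3-3)k}\le e^{-k}.
$$
So this line contains a critical point $p$ of $u$ with
$|p-q|\le\arcsin e^{-k}$. In particular $|p-X^0|<3$ and
$\cos^2p_2\ge1/2$.

Let $A=D^2u(p)$. At the point $p$ we have
$$
\partial_{22}u=\partial_{23}u=0,\qquad
|\partial_{12}u|=\alpha|\cos p_2|,\qquad |\partial_{33}u|=\beta.
$$
As $|p|\le k$, this gives
$$
|\det A|=\alpha^2\beta\cos^2p_2\ge\tfrac12e^{p_1+2\sqrt2p_3-3k}
\ge\tfrac12e^{-6k}.
$$
Together with~\eqref{ubounds} we obtain
$$
\|A^{-1}\|\le\frac{\|A\|^2}{|\det A|}\le K,\qquad K:=128e^{10k}.
$$

Next we show that the critical point survives the perturbation. In the
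ball $B(p,1)\subset B(X^0,4)$ we have $\|D^3u\|\le K$
by~\eqref{ubounds}. Applying~\eqref{cauchy} once or twice with $s=3$,
we see that in the same ball
$$
|\nabla w|,\ \|D^2w\|\le e^{-31k}\le2^{-25}e^{-30k}=\frac1{16K^3}.
$$
Put $\sigma=1/(4K^2)$ and $g(\xi)=A^{-1}\nabla(u+w)(p+\xi)$. Then
$|g(0)|\le\sigma/4$, and for $|\xi|\le\sigma$,
\begin{equation}\label{near}
\|Dg(\xi)-I\|\le K\Big(K\sigma+\frac1{16K^3}\Big)\le\frac12.
\end{equation}
Therefore $|g(\xi)-\xi|\le3\sigma/4$ and $(\xi,g(\xi))>0$ when
$|\xi|=\sigma$. By Theorem A, $g$ vanishes at some $\xi$ with
$|\xi|<\sigma$. The point $p+\xi$ is critical for $u+w$, and it is
nondegenerate by~\eqref{near}.
\end{proof}

\section{Proof of Theorem 1}

We begin by showing that the first $t$ terms of the potential can be
prescribed. Set
$$
C_0=\max\big\{(400B_0/r_0)^2,\ 300/r_0\big\}.
$$
The proof of the next lemma is that of~\cite[Section~4]{BRV}, with a
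margin kept in the final inequality. For equal-weight formulas with
more general densities see Dai and Feng~\cite{DF}.

\begin{lemma}\label{jets}
Let $t\ge1$ and $N\ge C_0t^2$. For $l=1,\ldots,t$ let $H_l$ be a
homogeneous harmonic polynomial of degree $l$, and suppose that
\begin{equation}\label{small}
\sum_{l=1}^t(2l+1)\max_{S^2}|H_l|\le1.
\end{equation}
Then there are points $a_1,\ldots,a_N\in S^2$, not necessarily
distinct, for which $V_l=H_l$, $l=1,\ldots,t$.
\end{lemma}

\begin{proof}
Put $\tau=r_0/(4t)$ and $\delta=\tau/100$. Theorem B provides an
area-regular partition into sets $R_i$ of diameter at most $\delta$.
Fix points $x_i\in R_i$. If $y_i\in S^2$ is within geodesic distance
$\tau$ of $x_i$ for every $i$, then the sets $R_i\cup\{y_i\}$ form an
area-regular partition with diameters less than $2\tau\le r_0/(t+1)$.
Thus~\eqref{mz} holds for all such $y_1,\ldots,y_N$.

For $P\in\p_t$ let $y_i(s)\in S^2$ solve
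$$
y_i'(s)=\frac{\nabla_SP(y_i(s))}{\max\{|\nabla_SP(y_i(s))|,\,1/10\}},
\qquad y_i(0)=x_i,
$$
and put $a_i(P)=y_i(\tau)$. The vector field is tangent to the sphere
and locally Lipschitz in the point and in $P$. Hence $a_i(P)$ depends
continuously on $P$. Define $f:\p_t\to\p_t$ by
$$
f(P)=\sum_{i=1}^NG_{a_i(P)}-Q,\qquad Q=\sum_{l=1}^t(2l+1)H_l,
$$
and let $\Omega\subset\p_t$ be the open unit ball of the norm
$\int|\nabla_SP|\,d\mu$. In view of~\eqref{link} and Theorem A, it is
enough to check that $(P,f(P))>0$ on $\partial\Omega$.

Fix $P\in\partial\Omega$. Let $z_i$ be a point where $|\nabla_SP|$ is
largest in the closed cap of radius $\delta$ about $x_i$. Since $P$
has mean zero, \eqref{mz} yields
\begin{equation}\label{start}
\Big|\frac1N\sum_{i=1}^NP(x_i)\Big|
\le\sum_{i=1}^N\int_{R_i}|P(x_i)-P|\,d\mu
\le\frac\delta N\sum_{i=1}^N|\nabla_SP(z_i)|\le\frac\tau{20}.
\end{equation}
The points $y_i(s)$ move with speed at most $1$, so~\eqref{mz} applies
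to them for $0\le s\le\tau$. Using the inequality
$v^2/\max\{v,1/10\}\ge v-1/10$ for $v\ge0$, we get
\begin{equation}\label{gain}
\frac d{ds}\,\frac1N\sum_{i=1}^NP(y_i(s))\ge
\frac1N\sum_{i=1}^N|\nabla_SP(y_i(s))|-\frac1{10}\ge\frac1{10}.
\end{equation}
By~\eqref{start} and~\eqref{gain}, $\sum_iP(a_i(P))\ge N\tau/20$.
By~\eqref{poinc} and~\eqref{small}, $|(P,Q)|\le\pi$. Consequently
$$
(P,f(P))=\sum_{i=1}^NP(a_i(P))-(P,Q)\ge\frac{r_0N}{80t}-\pi>0.
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\theta=(1+\rho)/2$, and fix a positive integer $m$ with
$\theta^m\le e^{-38}$. Put
$$
k=\Big\lfloor\frac1m\sqrt{N/C_0}\Big\rfloor,\qquad t=mk,
$$
so that $N\ge C_0t^2$. Since $k$ grows like $\sqrt N$, for all
$N\ge N_\rho$ we have
\begin{equation}\label{large}
k\ge20,\qquad(\theta-\rho)k\ge10,\qquad\frac{4N}{1-\theta}\le e^k.
\end{equation}

Take the function $u$ from~\eqref{model} and set
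$$
H_l(x)=\kappa\,u_l(kx),\qquad\kappa=\tfrac12e^{-6k}.
$$
By~\eqref{ubounds} and the inequality $2l+1\le3^l$,
$$
\sum_{l=1}^t(2l+1)\max_{S^2}|H_l|\le
2\kappa\sum_{l\ge1}\frac{(6k)^l}{l!}\le1.
$$
So Lemma~\ref{jets} gives $N$ points of $S^2$ whose potential has
$V_l=H_l$ for $1\le l\le t$. Also $V_0=N$. For $|X|<k$ we can
therefore write
\begin{equation}\label{compare}
\frac{V(X/k)-N}\kappa+u(0)=u(X)+w(X),
\end{equation}
where
$$
w(X)=\sum_{l>t}\Big(\frac{V_l(X/k)}\kappa-u_l(X)\Big)
$$
is harmonic. If $|X|\le\theta k$, then $|V_l(X/k)|\le N\theta^l$
by~\eqref{exp} and $|u_l(X)|\le2e^{2k}\theta^l$ by~\eqref{ubounds}.
Hence, by~\eqref{large},
$$
|w(X)|\le\frac{4Ne^{6k}\theta^t}{1-\theta}
\le\frac{4N}{1-\theta}\,e^{-32k}\le e^{-31k},\qquad|X|\le\theta k.
$$

Now let $|x^0|\le\rho$ and $X^0=kx^0$. By~\eqref{large}, the ball
$B(X^0,10)$ lies in $B(0,\theta k)$. Lemma~\ref{crystal}
and~\eqref{compare} show that $V$ has a nondegenerate equilibrium at
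distance less than $4/k$ from $x^0$.

By compactness, finitely many open balls of radius $4/k$ centered at
nondegenerate equilibria cover the ball $|x|\le\rho$. By the implicit
function theorem, this remains true after a sufficiently small
displacement of the charges. We may thus assume that they are distinct
points of $S^2$. As $4/k\le C_\rho N^{-1/2}$, the first assertion
follows. For $\rho=1/2$, a comparison of volumes shows that the cover
has at least $(k/8)^3\ge cN^{3/2}$ balls. This proves the second
assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{vor}]
Start with the charges of Theorem~\ref{main}. All displacements below
are taken so small that at least $cN^{3/2}$ nondegenerate equilibria
persist. Move the charges along $S^2$ so that no four are coplanar,
and then move $a_1$ slightly into the ball. The sphere through any
four of $a_2,\ldots,a_N$ now has $a_1$ strictly inside. Both
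properties hold in an open set of configurations. For almost every
configuration in this set, no five charges are cospherical and all
equilibria are nondegenerate~\cite{MC}. Then~\eqref{morse} gives
$m_1,m_2\ge cN^{3/2}$ for large $N$, with a smaller $c$.

A Voronoi vertex is the center of a sphere that passes through four
charges and has no charge inside. By construction, $a_1$ must be one
of the four. So every Voronoi vertex is a vertex of the Voronoi region
of $a_1$. This region is a convex polyhedron with fewer than $N$
facets, and by Euler's formula it has at most $2N$ vertices. Finally,
every Voronoi cell contains a vertex, and every vertex lies in $15$
cells.
\end{proof}

\section{Proof of Theorem 2}

Put the origin at the center of the ball, and rescale so that
$\min_i|a_i|=|a_1|=1$. Then $r\le1$. We show that the field cannot
grow too fast away from the origin, whereas a fine mesh of equilibria
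would force it to do so.

Let $b_l$ be the norm of $V_l$ in $L^2(\mu)$, and let
$n=\lceil\sqrt{2N}\,\rceil$. We claim that
\begin{equation}\label{notflat}
\max_{1\le l\le2n-2}b_l\ge\frac1{8n}.
\end{equation}
To see this we use the test polynomial of Delsarte, Goethals, and
Seidel~\cite{DGS}. O the sphere $S^2$ define
$$
g(y)=\sum_{l=0}^{n-1}(2l+1)L_l(a_1\cdot y).
$$
Then $\max|g|=g(a_1)=n^2$ and $(g,g)=n^2$. Let
$h=h_0+\cdots+h_{2n-2}$ be the harmonic polynomial that equals $g^2$
on $S^2$, split into homogeneous terms. We have $h_0=n^2$, and
$(h_l,h_l)\le(g^2,g^2)\le n^6$. By the maximum principle, $h\ge0$ in
the closed unit ball. Hence~\eqref{repr} and~\eqref{exp} give
\begin{align*}
n^4=h(a_1)&\le\sum_{i=1}^N\frac1{|a_i|}\,h\Big(\frac{a_i}{|a_i|^2}\Big)
=\sum_{l=0}^{2n-2}(2l+1)(h_l,V_l)\\
&\le Nn^2+4n^5\max_{1\le l\le2n-2}b_l.
\end{align*}
Since $N\le n^2/2$, this proves~\eqref{notflat}.

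For $0<s<1$ consider the energy
$$
D(s)=\int_{B(0,s)}|\nabla V|^2\,dx=4\pi\sum_{l\ge1}l\,b_l^2s^{2l+1}.
$$
This series has nonnegative coefficients, so $\log D(s)$ is a convex
function of $\log s$. Thus $D(4s)/D(s)$ is nondecreasing. From
$b_l\le N$ and~\eqref{notflat} we get
\begin{equation}\label{doubling}
\frac{D(r/2)}{D(r/8)}\le\frac{D(1/2)}{D(1/8)}
\le N^2(8n)^2\,8^{4n}\le e^{C\sqrt N}.
\end{equation}

Suppose now that $0<\delta\le r/56$ and that every point of the ball
$|x|\le r/4$ is within $\delta$ of an equilibrium. Put
$M(s)=\max_{|x|\le s}|\nabla V(x)|$, and let $s+7\delta\le r/4$.
Applying~\eqref{cauchy} to the directional derivatives of $V$, we find
that $\|D^2V\|\le M(s+7\delta)/(2\delta)$ in the ball
$|x|\le s+\delta$. Integration along the segment to the nearest
equilibrium then gives
$$
M(s)\le\tfrac12M(s+7\delta).
$$
Therefore $M(r/8)\le2^{-j}M(r/4)$, where
$j=\lfloor r/(56\delta)\rfloor$. Since $|\nabla V|^2$ is subharmonic,
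$$
D(r/8)\le\mathrm{vol}\,B(0,r/4)\cdot4^{-j}M(r/4)^2\le4^{-j}D(r/2).
$$
Comparing with~\eqref{doubling}, we obtain $4^j\le e^{C\sqrt N}$. This
is false for $\delta=crN^{-1/2}$ with a sufficiently small $c$. So
some ball of this radius, centered in $|x|\le r/4$, contains no
equilibrium. Theorem~\ref{sharp} follows.\qed

\begin{thebibliography}{99}

\bibitem{ABK}
{\sc P. Arathoon, G. Ball, and M. D. Kvalheim}, {\em The Maxwell
conjecture is false}, arXiv:2607.27197 (2026).

\bibitem{BRV}
{\sc A. Bondarenko, D. Radchenko, and M. Viazovska}, {\em Optimal
asymptotic bounds for spherical designs}, Ann. of Math., 178 (2013),
443--452.

\bibitem{BL}
{\sc J. Bourgain and J. Lindenstrauss}, {\em Distribution of points on
spheres and approximation by zonotopes}, Israel J. Math., 64 (1988),
25--31.

\bibitem{DF}
{\sc F. Dai and H. Feng}, {\em Chebyshev-type cubature formulas for
doubling weights on spheres, balls, and simplexes}, Trans. Amer. Math.
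Soc., 372 (2019), 7425--7460.

\bibitem{DGS}
{\sc P. Delsarte, J. M. Goethals, and J. J. Seidel}, {\em Spherical
codes and designs}, Geom. Dedicata, 6 (1977), 363--388.

\bibitem{EFO}
{\sc H. Edelsbrunner, C. Fillmore, and G. Oliveira}, {\em Counting
equilibria of the electrostatic potential}, Proc. London Math. Soc.,
132 (2026); arXiv:2501.05315.

\bibitem{EP}
{\sc A. Enciso and D. Peralta-Salas}, {\em The finiteness conjecture
for equilibria of electric fields generated by point charges of one
sign}, arXiv:2609.03965 (2026).

\bibitem{GNS}
{\sc A. Gabrielov, D. Novikov, and B. Shapiro}, {\em Mystery of point
charges}, Proc. London Math. Soc., 95 (2007), 443--472.

\bibitem{KM}
{\sc J. Korevaar and J. L. H. Meyers}, {\em Spherical Faraday cage for
the case of equal point charges and Chebyshev-type quadrature on the
sphere}, Integral Transforms Spec. Funct., 1 (1993), 105--117.

\bibitem{KS}
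{\sc A. B. J. Kuijlaars and E. B. Saff}, {\em Asymptotics for minimal
discrete energy on the sphere}, Trans. Amer. Math. Soc., 350 (1998),
523--538.

\bibitem{Max}
{\sc J. C. Maxwell}, {\em A Treatise on Electricity and Magnetism},
Vol.~1, Clarendon Press, Oxford, 1873.

\bibitem{MNW}
{\sc H. N. Mhaskar, F. J. Narcowich, and J. D. Ward}, {\em Spherical
Marcinkiewicz--Zygmund inequalities and positive quadrature}, Math.
Comp., 70 (2001), 1113--1130.

\bibitem{MC}
{\sc M. Morse and S. S. Cairns}, {\em Critical Point Theory in Global
Analysis and Differential Topology}, Academic Press, New York, 1969.

\bibitem{OCC}
{\sc D. O'Regan, Y. J. Cho, and Y. Q. Chen}, {\em Topological Degree
Theory and Applications}, Chapman \& Hall/CRC, 2006.

\bibitem{T}
{\sc Y.-L. Tsai}, {\em Maxwell's conjecture on three point charges
with equal magnitudes}, Physica D, 309 (2015), 86--98.

\bibitem{Z}
{\sc V. Zolotov}, {\em Upper bounds for the number of isolated
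critical points via the Thom--Milnor theorem}, Anal. Math. Phys., 13
(2023).

\end{thebibliography}
\end{document}
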